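\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Corollary}[Theorem]{\sc Corollary}

\def\C{{\mathbb{C}}}
\def\Q{{\mathbb{Q}}}
\def\Z{{\mathbb{Z}}}
\def\A{{\mathbb{A}}}
\def\HH{{\mathbb{H}}}
\def\Gm{{\mathbb{G}_m}}
\def\cA{{\mathcal{A}}}
\def\cF{{\mathcal{F}}}
\def\cG{{\mathcal{G}}}
\def\cH{{\mathcal{H}}}
\def\cM{{\mathcal{M}}}
\def\cN{{\mathcal{N}}}
\def\cO{{\mathcal{O}}}
\def\cR{{\mathcal{R}}}
\def\cV{{\mathcal{V}}}
\def\cW{{\mathcal{W}}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cores}{cor}
\def\pf{{\noindent{\sc Proof: }}}

\begin{document}

\title{Noether's Problem for Dihedral, Semidihedral and Quaternion Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

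\begin{abstract}
We solve Noether's problem for the $2$-groups of maximal class over every field $k$. We show that the invariant field $k(G)$ is rational when $G$ is a dihedral or a semidihedral $2$-group. It follows that every dihedral group has a generic polynomial over every infinite field. For a generalised quaternion group $G$ we determine the fields $k$ for which $k(G)$ is rational, and we show that over all other fields it is not even retract rational. Over $\Q$ the answer is negative exactly for the quaternion groups of order at least $16$. The obstruction is found with the coniveau filtration on an approximation to the classifying space $BG$.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ acts on the rational function field $k(x_g : g \in G)$ by permuting the variables. Let $k(G)$ be the field of invariants. Noether's problem asks whether $k(G)$ is rational, i.e.\ purely transcendental, over $k$. If it is, and $k$ is infinite, then $G$ has a generic polynomial over $k$: a single polynomial with independent parameters whose specialisations give all Galois extensions with group $G$ of all fields containing $k$.

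Lenstra solved the problem for abelian groups \cite{len74}. The answer is negative for a cyclic $2$-group of order at least $8$ over $\Q$, and Saltman showed that such a group does not even have a generic polynomial over $\Q$ \cite{sal82}. The next $2$-groups to consider are those of maximal class. Let $N \geq 4$ be a power of $2$. The groups of maximal class and order $2N$ are generated by $r$ and $j$, subject to $r^N=1$ and
\begin{align*}
 j^2 &= 1, & jrj^{-1} &= r^{-1} && \text{(dihedral)},\\
 j^2 &= 1, & jrj^{-1} &= r^{N/2-1} && \text{(semidihedral, $N \geq 8$)},\\
 j^2 &= r^{N/2}, & jrj^{-1} &= r^{-1} && \text{(quaternion)}.
\end{align*}

In order $8$ the answer is classical and positive, the quaternion case being due to Gr\"obner \cite{gro34}. Black constructed generic extensions for the dihedral groups of order $8$ and $16$, and for larger dihedral $2$-groups under assumptions on $k$ \cite{bla99}. Chu, Hu and Kang proved that $k(G)$ is rational for the dihedral and semidihedral groups of order $16$ \cite{chk04}. Serre proved that the quaternion group of order $16$ has no generic polynomial over $\Q$ (\cite{gms03}, 34.7), while Kang showed that its invariant field is rational if the eighth roots of unity generate a cyclic extension of $k$ \cite{kan05}. For arbitrary $N$, Hu and Kang proved rationality when $k$ contains a root of unity of order $N/2$ \cite{huka10}. As far as we know, over $\Q$ both Noether's problem and the existence of generic polynomials have remained open for all three families in every order from $32$ on. We refer to \cite{jly02} for the history of these questions.

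This paper settles both questions. We show that
\begin{center}
$k(G)$ is rational for every dihedral or semidihedral $2$-group $G$ and every field $k$
\end{center}
[Theorem \ref{dihedral}]. Consequently a dihedral group of any order has a generic polynomial over every infinite field [Corollary \ref{generic}]. Now let $G$ be the quaternion group of order $2N$ and suppose that the characteristic of $k$ is not $2$. Let $\omega$ be a primitive $N$th root of unity and put $L = k(\omega+\omega^{-1})$. We show that
\begin{center}
$k(G)$ is rational if and only if $L=k$ or $-1$ is a sum of two squares in $L$.
\end{center}
When this condition fails, no finite group with Sylow $2$-subgroup $G$ has a generic polynomial over $k$ [Theorem \ref{quaternion}].

The difficulty in the positive results comes from the cyclic subgroup $\langle r \rangle$. Once the quadratic subextension is fixed, Galois extensions with group $G$ are parametrised by a torsor under a torus, and this torus inherits the irrationality of the cyclic case. So one has to let the quadratic extension vary. We show that the total space of the resulting family is stably birational to an explicit algebraic group, in which the quadratic extension appears as the field of eigenvalues of a twisted norm. For the negative result we use an unramified class of degree three, as Serre did in order $16$. We prove that it is non-zero by a calculation of second Chern classes. Arguments of this last kind go back to Merkurjev \cite{mer02} and Peyre \cite{pey08}.

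The paper is organised as follows. Section 2 collects the standard facts that we need. In section 3 we introduce the algebraic group just mentioned and study its twisted conjugacy classes. Section 4 compares two families of tori. The dihedral and semidihedral groups are treated in section 5, and the quaternion groups in section 6.

\section{Brief Review of Rationality}

For varieties $X$ and $Y$ over a field, $X \approx Y$ means that they are birational over that field.

\subsection{Retract rationality}\label{retract}
A field is retract rational over $k$ if it is the function field of a $k$-variety whose identity map factors through an open subset of an affine space. Rational fields are retract rational. For infinite $k$, the field $k(G)$ is retract rational if and only if $G$ has a generic Galois extension over $k$ \cite{sal84}, and this holds if and only if $G$ has a generic polynomial over $k$ (\cite{jly02}, chapter 5).

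\subsection{The no-name lemma}\label{noname}
If $V$ is a faithful representation of a finite group $G$ and $W$ is any representation, then $k(V \oplus W)^G$ is purely transcendental of degree $\dim W$ over $k(V)^G$ (\cite{len74}, section 1).

\subsection{Twisting}\label{twist}
Let $\cG$ be a smooth connected affine group over $k$ and $\cN$ a smooth closed subgroup. If $X \to \cG/\cN$ is a $\cG$-equivariant morphism whose scheme-theoretic fibre over the base point is $Z$, then $X \cong \cG \times^{\cN} Z$.

For an affine $\cN$-variety $Z$, we write $Z'$ for the generic fibre of $\cG \times^{\cN} Z \to \cG/\cN$. It is a form of $Z$ over $k(\cG/\cN)$. The functor $Z \mapsto Z'$ preserves products and open immersions, takes representations to vector spaces, and takes equivariant torsors under a group $S$ to torsors under $S'$.

\subsection{Tori}
We use three facts about a torus $Q$ over a field, see \cite{vos98}.
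\begin{enumerate}
\item[(T1)] If the character lattice of $Q$ is a direct summand of a permutation lattice, then $Q$-torsors over fields are trivial. Hence an exact sequence of tori $1 \to Q \to Q_1 \to Q_2 \to 1$ gives $Q_1 \approx Q \times Q_2$.
\item[(T2)] If the character lattice has a basis which the Galois group permutes up to sign, then $Q$ is a product of Weil restrictions of one-dimensional tori. Hence it is rational.
\item[(T3)] If $Q$ is split by a Galois extension of degree $e$, then $H^1(F,Q)$ is killed by $e$ for every extension $F$ of the base field.
\end{enumerate}

\subsection{Unramified invariants}\label{unram}
Let $k$ have characteristic zero and let $\Gamma$ be a finite group. By an invariant of $\Gamma$ we mean a rule which assigns a class in $H^3(F,\Z/2)$ to each $\Gamma$-torsor over a field $F \supset k$, compatibly with extension of $F$. It is normalised if it vanishes on the trivial torsor. It is unramified if its values have zero residue at all discrete valuations that are trivial on $k$.

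An invariant is determined by its value on the generic torsor over $k(\Gamma)$ (\cite{gms03}, 12.3). Every unramified class of a retract rational field comes from $k$ (\cite{mer08}, 2.15). Hence, if $\Gamma$ has a non-zero normalised unramified invariant, then $k(\Gamma)$ is not retract rational.

\section{Twisted Conjugacy Classes}\label{conj}

In this section and the next, $k$ is a field of characteristic different from $2$, and $G$ is any of the three groups of order $2N$ defined in the introduction. Put $n = N/4$ and
\[ \Lambda = k[G]/(1+r^{N/2}). \]
Let $\zeta$ be the image of $r$ in $\Lambda$. Then $\Lambda = C \oplus Cj$, where $C = k[\zeta] \cong k[X]/(X^{N/2}+1)$. The algebra $C$ need not be a field, but it is a Galois algebra over $k$ of degree $2n$ with group $\Pi = (\Z/N)^\times$.

We name three elements of $\Pi$. Let $\sigma$ be the automorphism $\zeta \mapsto \zeta^5$, let $x \mapsto \bar{x}$ be the automorphism $\zeta \mapsto \zeta^{-1}$, and let $\tau$ be conjugation by $j$. The subgroup $\langle \sigma \rangle$ consists of the residues congruent to $1$ modulo $4$ and has order $n$. In all three cases $\tau$ has order $2$ and is congruent to $3$ modulo $4$. Hence
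\[ \Pi = \langle \sigma \rangle \times \langle \tau \rangle = \langle \sigma \rangle \times \langle -1 \rangle . \]
So $E = C^\tau$ and $C^+ = \{x \in C : \bar{x}=x\}$ are Galois algebras over $k$ with group $\langle \sigma \rangle$. They coincide unless $G$ is semidihedral.

Put $i = \zeta^n$. Then $i^2=-1$, $\tau(i)=-i$, $C^\sigma = k[i]$ and $C = k[i] \otimes_k E$. It follows that
\[ \Lambda = A \otimes_k E, \]
where $A$ is the quaternion algebra over $k$ generated by $i$ and $j$. If $G$ is dihedral or semidihedral then $A \cong M_2(k)$. If $G$ is quaternion then $A = \HH := (-1,-1)_k$. We extend $\sigma$ to $\Lambda$ as $1 \otimes \sigma$, and write $\Nrd, \Trd : \Lambda \to E$ for the reduced norm and trace.

Consider the following algebraic groups over $k$:
\[ \cG = \Lambda^\times, \qquad T = C^\times, \qquad \cN = T \cup Tj, \qquad \cH = \{ \phi \in \cG : \Nm_{E/k}(\Nrd \phi) = 1 \}. \]
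The group $\cH$ is smooth and connected of dimension $N-1$. The reduced norm restricts to $\Nm_{C/E}$ on $C$, so $T^1 = T \cap \cH$ is the norm one torus of $C/k$.

\begin{Lemma}\label{rational}
The variety $\cH$ is rational over $k$ if $\Lambda \cong M_2(E)$ as an $E$-algebra, and also if $E \cong k^n$.
\end{Lemma}

\pf In the first case $\cH$ is isomorphic, as a variety, to the product of the Weil restriction $R_{E/k}(SL_2)$ and the norm one torus of $E/k$. The first factor is rational. Since $E/k$ is cyclic, $a \mapsto \sigma(a)/a$ identifies $E^\times/\Gm$ with the second factor, and $E^\times/\Gm$ is open in a projective space.

In the second case $\cH$ consists of the $(\phi_1,\dots,\phi_n) \in (A^\times)^n$ with $\Nrd(\phi_1 \cdots \phi_n)=1$. So it is isomorphic as a variety to $(A^\times)^{n-1} \times SL_1(A)$. The last factor is a smooth affine quadric with a rational point. \qed

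\medskip

Let $\cG$ act on $\cH$ by twisted conjugation, $g * \phi = \sigma(g)\,\phi\, g^{-1}$. The subgroup $\cN$ preserves $T^1$, and for $t \in T$ and $y \in T^1$ we have
\begin{align}\label{action}
 t * y = \sigma(t)\,t^{-1}\, y, \qquad j * y = \tau(y).
\end{align}
The next lemma is a twisted form of the usual description of regular semisimple classes by a maximal torus.

\begin{Lemma}\label{weyl}
$\cH \approx \cG \times^{\cN} T^1$.
\end{Lemma}

\pf For $\phi \in \cH$ define the twisted norm
\[ M = M(\phi) = \sigma^{n-1}(\phi) \cdots \sigma(\phi)\,\phi . \]
Then
\[ M(g*\phi) = gMg^{-1}, \qquad \sigma(M) = \phi M \phi^{-1}, \qquad \Nrd M = 1. \]
By the second identity, $s = \Trd M$ is fixed by $\sigma$. So $s$ is a morphism $\cH \to \A^1$, and it is $\cG$-invariant by the first identity. The element $P = 2M - s$ satisfies
\[ \Trd P = 0, \qquad \Nrd P = 4-s^2, \qquad \sigma(P) = \phi P \phi^{-1}. \]
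Let $\cH^\circ \subset \cH$ be the open subset where $4-s^2$ is invertible. On $T^1$ the map $M$ is the norm from $C$ to $k[i]$, and it maps $T^1$ onto the norm one torus of $k[i]/k$. Hence $T^1 \cap \cH^\circ$ is not empty.

Let $O = \{ p \in \Lambda : \Trd p = 0,\ \Nrd p = 1 \}$. Over the algebraic closure this is a product of $n$ regular semisimple conjugacy classes in $M_2$. So $g \mapsto gig^{-1}$ identifies $\cG/T$ with $O$, and $\cG/\cN$ with $O/\{\pm 1\}$. The formula $P/\sqrt{4-s^2}$ defines a morphism to $O$ from an \'etale double cover of $\cH^\circ$. It descends to a $\cG$-equivariant morphism
\[ \pi : \cH^\circ \to \cG/\cN . \]

We calculate the fibre of $\pi$ over the base point $\pm i$. Let $R$ be a $k$-algebra and let $\phi \in \cH^\circ(R)$ lie in the fibre. Then $P \in R^\times \cdot i$, so $\sigma(P)=P$. Hence $\phi$ commutes with $i$, which means that $\phi \in T^1(R)$. Conversely, if $\phi \in (T^1 \cap \cH^\circ)(R)$ then $M \in R[i]$. So $P = \lambda i$ with $\lambda \in R$ and $\lambda^2 = 4-s^2$, and $\pi(\phi) = \pm i$.

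By \ref{twist} we get $\cH^\circ \cong \cG \times^{\cN} (T^1 \cap \cH^\circ)$. As $\cH$ and $T^1$ are irreducible, this proves the lemma. \qed

\section{Two Families of Tori}\label{tori}

The field $k(\Lambda)^G$ is the function field of $\cG/G = \cG \times^{\cN} Y$, where
\[ Y = \cN/G = T/\langle \zeta \rangle . \]
Here $T$ acts on $Y$ by translation and $j$ acts by $\tau$. In this section we compare the twists $Y'$ and $(T^1)'$ over the field $\Omega = k(\cG/\cN)$.

Let $T^+ = (C^+)^\times$, let $S$ be the kernel of the surjection $T \to T^+$, $t \mapsto t\bar{t}$, and let $S_0 = S/\langle \zeta \rangle$. These are tori of dimension $n$. Fix a primitive $N$th root of unity $\omega$ in a separable closure of $k$. The character lattice of $T$ is $\Z[\Pi]$, where the basis element $[a]$ is given by the algebra map $\zeta \mapsto \omega^a$. Hence the character lattices of $S$ and $S_0$ are
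\[ \cR = \Z[\Pi]/(1+[-1]) = \Z[\sigma]/(\sigma^n-1) \qquad \text{and} \qquad I = (N,\ \sigma-5) \subset \cR . \]
We will use the elementary fact that
\begin{align}\label{five}
 (5^n-1)/N \text{ is an odd integer.}
\end{align}

The group $\cN$ acts on $S$ and $S_0$ by conjugation, that is, through $\langle \tau \rangle \subset \Pi$. So the twists $S'$ and $S_0'$ are $\Omega$-tori with character lattices $\cR$ and $I$, on which the Galois group of $\Omega$ acts through a homomorphism to $\Pi$.

\begin{Lemma}\label{lattice}
The varieties $S'$ and $S_0' \times \A^n$ are rational over $\Omega$.
\end{Lemma}

\pf For $S'$ this is (T2). For $S_0'$ we begin with Lenstra's d\'evissage (\cite{len74}, section 2).

By (\ref{five}), the ideal $I \otimes \Z_{(2)}$ is generated by the non-zero-divisor $\sigma-5$. Also $I[1/2] = \cR[1/2]$. Hence $I$ is a projective $\cR$-module of rank one. Let $I^+$ denote $I$ with the same action of $\sigma$ but with $-1 \in \Pi$ acting trivially. For $d \mid n$ let $Q_d$ be the $\Omega$-torus with character lattice
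\[ I_d = I^+/(\sigma^d-1)I^+ . \]
This lattice is projective over $\Z[\sigma]/(\sigma^d-1)$, so (T1) applies to $Q_d$. For $2d \mid n$, flatness of $I$ gives an exact sequence
\[ 0 \longrightarrow I^+/(\sigma^d+1)I^+ \xrightarrow{\ \sigma^d-1\ } I_{2d} \longrightarrow I_d \longrightarrow 0 . \]
The left hand term is isomorphic to the ideal generated by $I$ in the cyclotomic ring $\Z[\sigma]/(\sigma^d+1)$. This ideal contains $N$, and the only prime above $2$ is generated by $1-\sigma$. So the left hand term is free of rank one over the cyclotomic ring, and its torus is rational by (T2). Hence $Q_{2d} \approx Q_d \times \A^d$. As $Q_1 = \Gm$, the torus $Q = Q_n$ with character lattice $I^+$ is rational.

Now consider the exact sequence of $\Pi$-lattices
\[ 0 \longrightarrow I \longrightarrow I^+ \otimes \Z[\Pi/\langle \sigma \rangle] \longrightarrow I^+ \longrightarrow 0 . \]
It gives $1 \to Q \to R_{K/\Omega}(Q_K) \to S_0' \to 1$ for a quadratic \'etale algebra $K$ over $\Omega$. By (T1),
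\[ S_0' \times \A^n \approx S_0' \times Q \approx R_{K/\Omega}(Q_K). \]
The last variety is a Weil restriction of a rational variety, so it is rational. \qed

\medskip

For $\ell = 1$ and $\ell = 5$ define
\[ Y_\ell = \{ (y,f) \in T \times T^+ : y\bar{y} = \sigma(f)\, f^{-\ell} \}. \]
The projection $Y_\ell \to T^+$ is an $S$-torsor. We let $\cN$ act on $Y_\ell$ by
\[ t \cdot (y,f) = (\sigma(t)\,t^{-\ell}\,y,\ t\bar{t}\,f), \qquad j \cdot (y,f) = (\tau(y), \tau(f)). \]
This is an action because $\Pi$ is abelian and $j^2 = \pm 1 \in T$ acts trivially. The formulas for the second coordinate define an action of $\cN$ on $T^+$.

\begin{Lemma}\label{isogeny}
$Y' \times \A^{2n} \approx Y_5' \times \A^{2n}$ over $\Omega$.
\end{Lemma}

\pf The map $t \mapsto t\bar{t}$ makes $Y$ an $S_0$-torsor over $T^+$. Since $\sigma(\zeta) = \zeta^5$, the formula
\[ t \mapsto (\sigma(t)\,t^{-5},\ t\bar{t}) \]
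defines an $\cN$-equivariant morphism $Y \to Y_5$ over $T^+$. It is a morphism of torsors with respect to the homomorphism $\lambda : S_0 \to S$, $\lambda(t) = \sigma(t)t^{-5}$. On characters $\lambda$ is the map $\sigma-5 : \cR \to I$, whose cokernel has odd order by (\ref{five}).

Twist these torsors and take their generic fibres over $(T^+)'$. Over the function field $F$ of $(T^+)'$ we obtain an $S_0'$-torsor $U$, and the $S'$-torsor $U_5$ induced from it by $\lambda$. The morphism $U \to U_5$ gives $U \times U_5 \cong U \times S'$.

Multiplication by an odd integer on $S_0'$ factors through $\lambda$. For any field $F_1 \supset F$, the group $H^1(F_1,S_0')$ is killed by $2n$, by (T3). So $\lambda$ is injective on $H^1(F_1,S_0')$. Taking $F_1 = F(U_5)$, we see that $U$ has a point over this field. Hence $U \times U_5 \approx S_0' \times U_5$.

By lemma \ref{lattice} we now have, over $F$,
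\[ U \times \A^{2n} \approx U \times S' \times \A^n \approx U_5 \times S_0' \times \A^n \approx U_5 \times \A^{2n}. \]
The function fields of $U$ and $U_5$ are those of $Y'$ and $Y_5'$. \qed

\begin{Lemma}\label{five-one}
$Y_5' \approx (T^1)' \times \A^1$ over $\Omega$.
\end{Lemma}

\pf Let $\cN$ act linearly on $C$ by $t \cdot z = t^2 z$ and $j \cdot z = \tau(z)$, and let $Z \subset C$ be the open subset of units. For $(y,f) \in Y_5$ and $z \in Z$ put
\[ y_1 = y\, f^2\, z/\bar{z} . \]
Then $y_1\bar{y}_1 = y\bar{y}f^4 = \sigma(f)f^{-1}$, so $(y_1,f) \in Y_1$. The action of $t \in T$ multiplies $y_1$ by
\[ \sigma(t)\,t^{-5} \cdot (t\bar{t})^2 \cdot t^2/\bar{t}^{\,2} = \sigma(t)\,t^{-1}, \]
and the action of $j$ replaces $y_1$ by $\tau(y_1)$. So $(y,f,z) \mapsto (y_1,f,z)$ is an $\cN$-equivariant isomorphism $Y_5 \times Z \cong Y_1 \times Z$ over $Z$. The twist $Z'$ is a non-empty open subset of a vector space over the infinite field $\Omega$, so it has a rational point. Taking fibres over this point gives $Y_5' \cong Y_1'$.

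Since $C^+/k$ is cyclic with group $\langle \sigma \rangle$, the map $f \mapsto \sigma(f)/f$ makes $T^+$ a $\Gm$-torsor over the norm one torus of $C^+/k$. Hence $(y,f) \mapsto y$ makes $Y_1$ a $\Gm$-torsor over $T^1$. This map is $\cN$-equivariant by (\ref{action}), and the action of $\Gm$ commutes with that of $\cN$. So $Y_1'$ is a $\Gm$-torsor over $(T^1)'$, and such a torsor is generically trivial. \qed

\begin{Theorem}\label{structure}
Let $k$ have characteristic different from $2$, and let $G$ be a dihedral, semidihedral or quaternion $2$-group of order $2N$. Then $k(G)$ is isomorphic to the function field of $\cH \times \A^{N+1}$.
\end{Theorem}

\pf The regular representation of $G$ is the direct sum of the faithful representation $\Lambda$ and a representation of dimension $N$. By \ref{noname}, $k(G)$ is the function field of $\cG/G \times \A^N$, which is that of $Y' \times \A^N$. As $N \geq 2n$, lemmas \ref{isogeny} and \ref{five-one} identify it with the function field of $(T^1)' \times \A^{N+1}$. By lemma \ref{weyl}, the function field of $(T^1)'$ is $k(\cH)$. \qed

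\section{Dihedral and Semidihedral Groups}

\begin{Theorem}\label{dihedral}
Let $G$ be a dihedral or semidihedral $2$-group and let $k$ be any field. Then $k(G)$ is rational over $k$.
\end{Theorem}

\pf In characteristic $2$, the field $k(G)$ is rational for every $2$-group by Kuniyoshi's theorem \cite{kun56}. In other characteristics we have $\Lambda \cong M_2(E)$, so the result follows from theorem \ref{structure} and lemma \ref{rational}. \qed

\begin{Corollary}\label{generic}
A dihedral group of any order has a generic polynomial over every infinite field.
\end{Corollary}

\pf A dihedral group is a semidirect product $B \rtimes G$, where $B$ is cyclic of odd order and $G$ is $\Z/2$, $(\Z/2)^2$ or a dihedral $2$-group of order at least $8$. The group $G$ has a generic extension; this is classical in the first two cases and follows from theorem \ref{dihedral} in the third. Saltman proved that cyclic groups of odd order have generic extensions. He also proved that $B \rtimes G$ has a generic extension if $B$ is abelian, the orders of $B$ and $G$ are coprime, and both groups have generic extensions (\cite{sal82}, sections 2 and 3). Now apply \ref{retract}. \qed

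\medskip

Black showed that a group with a generic extension over a number field $K$ has the arithmetic lifting property over $K$ \cite{bla99}. Hence every dihedral extension of a number field $K$ is a specialisation of a regular Galois extension of $K(t)$ with the same group.

\section{The Quaternion Groups}

In this section $G$ is the quaternion group of order $2N$, the characteristic of $k$ is not $2$, and $L = k(\omega+\omega^{-1})$. The algebra $E$ is a product of copies of $L$, and $\Lambda = \HH \otimes_k E$. The algebra $\HH \otimes_k L$ is split exactly when $-1$ is a sum of two squares in $L$. So lemma \ref{rational} covers all fields except those satisfying the following condition, which we assume in the next three lemmas:
\begin{align}\label{bad}
 d := [L:k] > 1, \quad \text{and} \quad V := \HH \otimes_k L \text{ is a division algebra.}
\end{align}

This condition forces $k$ to have characteristic zero. The subfield $L[i]$ of $V$ is isomorphic to $k(\omega)$. From now on $\zeta$ denotes a primitive $N$th root of unity in $L[i]$, and we identify $G$ with the subgroup $\langle \zeta, j \rangle$ of $V^\times$. All its elements have reduced norm $1$. We regard $V$ as a representation of $G$ over $k$, by left multiplication.

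The extension $L/k$ is cyclic and $d$ divides $N/4$. In particular $d$ is even. Let $\gamma$ generate $\Gal(L/k)$, and let it act on $V$ as $1 \otimes \gamma$. As $\gamma$ fixes $i$, we have $\gamma(\zeta) = \zeta^{1+4m}$ for some integer $m$. Hence $\Gal(k(\omega)/k) = \pm\Delta \subset \Pi$, where
\[ \Delta = \{ 1 + (N/d)\,t : 0 \leq t < d \}. \]

Let $P$ be a left $G$-torsor over a field $F \supset k$. The equivariant maps $v : P \to V$ form a twisted form of the vector space $V \otimes_k F$, so we can choose $v$ with invertible values. Its reduced norm is $G$-invariant. We put
\[ a = \Nrd(v) \in (L \otimes_k F)^\times, \qquad b = \Nm_{L/k}(a) \in F^\times, \]
\[ u(P) = (b) \cup (-1) \cup (-1) \in H^3(F,\Z/2). \]
Another choice of $v$ has the form $vq$ with $q \in (V \otimes_k F)^\times$. This changes $u(P)$ by the corestriction of $(\Nrd q) \cup (-1) \cup (-1)$, which is zero. So $u$ is an invariant of $G$, and it is clearly normalised. It comes from the Rost invariant of $SL_1(V)$ by corestriction from $L$ to $k$.

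\begin{Lemma}\label{unramified}
The invariant $u$ is unramified.
\end{Lemma}

\pf Write $v = x + yj$, where $x$ and $y$ take values in $L[i]$, and put $z = x^2+y^2$. We may choose $v$ so that $z$ is also invertible. Left multiplication of $v$ by $\zeta$ multiplies $z$ by $\zeta^2$. Left multiplication by $j$ replaces $(x,y)$ by $(-\bar{y},\bar{x})$, and so replaces $z$ by $\bar{z}$. It follows that
\[ \phi = \gamma(v)^{-1}\,(z/\bar{z})^m\, v \]
is unchanged by both operations. Hence $\phi \in (V \otimes_k F)^\times$, and
\begin{align}\label{norm}
 a/\gamma(a) = \Nrd \phi .
\end{align}

Let $\nu$ be a discrete valuation of $F$, trivial on $k$, with residue field $\kappa$. The residue of $u(P)$ at $\nu$ is $\nu(b) \cdot (-1) \cup (-1)$. So we may assume that $\HH \otimes_k \kappa$ is a division algebra, and we have to show that $\nu(b)$ is even.

Let $\nu_1, \dots, \nu_g$ be the extensions of $\nu$ to the factors of $L \otimes_k F$. They are unramified, $\gamma$ permutes them transitively, and they have a common residue degree $f = d/g$. We have $\nu(b) = f \sum_h \nu_h(a)$. If $f>1$ then $f$ is even. If $f=1$, then $\HH$ is a division algebra over the residue field of each $\nu_h$, so reduced norms have even valuation. By (\ref{norm}) the $d$ integers $\nu_h(a)$ then have the same parity, and their sum is even. \qed

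\medskip

To show that $u \neq 0$ we need a calculation of Chern classes. For the next lemma, assume that $k \subset \C$. Choose an idempotent $\varepsilon$ of rank one in $\HH \otimes_k \C \cong M_2(\C)$. Right multiplication by $\varepsilon$ cuts out a complex representation $W = (V \otimes_k \C)\,\varepsilon$ of $G$, of dimension $2d$.

\begin{Lemma}\label{chern}
There is no virtual representation $\rho$ of $G$ over $k$ with $c_2(\rho \otimes_k \C) = c_2(W)$ in $H^4(BG,\Z)$.
\end{Lemma}

\pf We restrict to $\langle \zeta \rangle$, whose integral cohomology ring is $\Z[x]/(Nx)$. An eigenvalue $\omega^w$ of $\zeta$ contributes the factor $1+wx$ to the total Chern class. Call $w \in \Z/N$ a weight. We calculate modulo the ideal $(2d,x^3)$. Since $2d$ divides $N/2$, the weights $0$ and $N/2$ contribute $1$.

Let $w \neq 0, N/2$ be a weight, represented by an integer exactly divisible by $2^e$. Its $\Delta$-orbit consists of the weights $w(1+Dt)$ for $0 \leq t < d'$, where $D = N/d$ and $d' = \max(1, d/2^e)$. This orbit does not contain $-w$. So the $\pm\Delta$-orbit of $w$ contributes $1 - s_w x^2$, where
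\[ s_w = w^2 \sum_{t=0}^{d'-1} (1+Dt)^2 = w^2 d' \Big( 1 + D(d'-1) + \frac{D^2 (d'-1)(2d'-1)}{6} \Big). \]
As $4$ divides $D$, the bracket is a $2$-adic unit. Hence $s_w \equiv d \pmod{2d}$ for odd $w$, and $s_w \equiv 0 \pmod{2d}$ for even $w$.

The weights of $W$ form a single orbit of odd weights, each occurring once. So the total Chern class of $W$ is congruent to $1+dx^2$.

The weights of a representation defined over $k$ are permuted by $\pm\Delta$. The odd weights come from the summand on which $r^{N/2}$ acts by $-1$, and this summand is a $\Lambda$-module. By (\ref{bad}), $\Lambda$ is a product of division algebras. So a simple $\Lambda$-module is two-dimensional over one of the fields into which $C$ decomposes, and every odd weight has even multiplicity. Hence the total Chern class of a representation defined over $k$ is congruent to $1$. The same then holds for virtual representations. \qed

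\medskip

We now work on one of Totaro's algebraic approximations to $BG$ \cite{tot99}, modulo a step of the filtration by codimension of support. This filtration was used on the same varieties by Deshpande for algebraic cobordism \cite{des09}. Here we need it for the Grothendieck group of coherent $\HH$-modules.

\begin{Lemma}\label{nonzero}
The invariant $u$ is not zero.
\end{Lemma}

\pf For $g \neq 1$ in $G$, the element $g-1$ is invertible in $V$. So $G$ acts freely on $V - \{0\}$, and $X = (V-\{0\})/G$ is a smooth variety over $k$. Let $P$ be the generic fibre of $V - \{0\} \to X$. We can take $v$ to be the inclusion, and then $b$ is the invariant polynomial $\Nm_{L/k} \circ \Nrd$ on $V$.

Suppose that $u(P)=0$. The class $(b) \cup [\HH]$ vanishes only if $b$ is a reduced norm (\cite{ms82}, 12.2). So $b = \Nrd(q)$ for some $q \in \HH \otimes_k k(X)$. The extension $L/k$ and the element $q$ are defined over a finitely generated subfield of $k$, and (\ref{bad}) still holds there. Hence we may assume that $k \subset \C$.

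Let $\cA = \HH \otimes_k \cO_X$. Let $\cV$ be the vector bundle on $X$ associated to the representation $V$, and let $\cF = V \otimes_k \cO_X$ be the trivial bundle. Both are right $\cA$-modules, and $\cF \cong \cA^d$. Left multiplication by $v$ is an $\cA$-linear map $\mu : \cF \to \cV$. Both bundles pull back to $V \otimes_k \cO$ on $V-\{0\}$, and there $\mu$ has determinant $b^2$. Left multiplication by $q^{-1}$ on the first summand of $\cA^d$ is an $\cA$-linear automorphism $\theta$ of the generic fibre of $\cF$, with determinant $b^{-2}$.

Use $\mu\theta$ to identify the generic fibres of $\cF$ and $\cV$, and let $\cW = \cF \cap \cV$. Since $\mu\theta$ has determinant $1$ on an \'etale cover of $X$, the sheaves $\cV/\cW$ and $\cF/\cW$ have the same length at every point $\xi$ of codimension one. The ring $\cA_\xi$ has only one simple module, so the two stalks at $\xi$ have the same composition factors. The localisation sequence for codimension of support now gives
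\begin{align}\label{support}
 [\cV] - [\cF] = [\cV/\cW] - [\cF/\cW] = [\cM_1] - [\cM_2]
\end{align}
in the Grothendieck group of coherent $\cA$-modules, where $\cM_1$ and $\cM_2$ are supported in codimension at least two.

The functor $\cM \mapsto \cM_\C\,\varepsilon$ from coherent $\cA$-modules to coherent sheaves on $X_\C$ is exact, and $\cM_\C$ is the direct sum of two copies of $\cM_\C\,\varepsilon$. Let $\cM$ be supported in codimension at least two. Its cycle of codimension two becomes divisible by $2$ over $\C$. Subvarieties of $X$ are geometrically reduced, so this cycle is $2Z$ for a cycle $Z$ on $X$. The cycle of $\cM_\C\,\varepsilon$ is then $Z_\C$. Hence $[\cM_\C\,\varepsilon]$ comes from $K_0(X)$, modulo classes supported in codimension at least three.

Apply this to (\ref{support}). The bundle $\cF_\C\,\varepsilon$ is trivial, and $\cV_\C\,\varepsilon$ is the bundle associated to $W$. Classes supported in codimension at least three have $c_1=c_2=0$. So the bundle associated to $W$ has the same second Chern class as an element coming from $K_0(X)$.

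By homotopy invariance and localisation in equivariant $K$-theory \cite{tho87}, every element of $K_0(X)$ is associated to a virtual representation of $G$ over $k$. The complement of the origin in $V \otimes_k \C$ is $(8d-2)$-connected, so $H^4(X(\C),\Z) \cong H^4(BG,\Z)$. This contradicts lemma \ref{chern}. \qed

\begin{Theorem}\label{quaternion}
Let $G$ be the quaternion group of order $2N$, let $k$ be a field of characteristic different from $2$, and let $L = k(\omega+\omega^{-1})$.
\begin{enumerate}
\item If $L=k$, or if $-1$ is a sum of two squares in $L$, then $k(G)$ is rational over $k$.
\item Otherwise $k(\Gamma)$ is not retract rational over $k$, for any finite group $\Gamma$ having $G$ as a Sylow $2$-subgroup. In particular $\Gamma$ has no generic polynomial over $k$.
\end{enumerate}
\end{Theorem}

\pf Part (1) follows from theorem \ref{structure} and lemma \ref{rational}.

In part (2), condition (\ref{bad}) holds. A $\Gamma$-torsor $P$ over $F$ is a $G$-torsor over $G \backslash P = \operatorname{Spec} F_1$, where $F_1$ is an \'etale $F$-algebra of odd degree $[\Gamma:G]$. Put $\tilde{u}(P) = \cores_{F_1/F}\, u(P)$. This is a normalised invariant of $\Gamma$. It is unramified by lemma \ref{unramified}, because residues commute with corestriction. By \ref{unram} and lemma \ref{nonzero}, it is enough to show that $\tilde{u}(P) = u(P_0)$ when $P$ is induced from a $G$-torsor $P_0$.

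We first check that $\Trd(h) = \Trd(g^{-1}hg)$ whenever $g \in \Gamma$ and both $h$ and $g^{-1}hg$ lie in $G$. If $h$ has order at most $4$, its reduced trace is determined by its order. Otherwise $h$ and $g^{-1}hg$ generate the same subgroup of $\langle \zeta \rangle$, so $g$ normalises $\langle h \rangle$. The automorphism group of $\langle h \rangle$ is a $2$-group, and $G$ is a Sylow $2$-subgroup of the normaliser of $\langle h \rangle$. So $g$ acts on $\langle h \rangle$ as an element of $G$ does, and $g^{-1}hg = h^{\pm 1}$.

Let $P_0$ be given by a homomorphism $\chi$ from the absolute Galois group of $F$ to $G$. Over each factor of $F_1$, the $G$-torsor $P$ is given by $g^{-1}\chi g$ for some $g \in \Gamma$, and there $\chi$ takes values in $H = G \cap gGg^{-1}$. The inclusion $H \to V^\times$ and the homomorphism $h \mapsto g^{-1}hg$ have the same reduced trace. So the two $(L[H],V)$-bimodule structures that they define on $V$ are isomorphic, which means that they are conjugate by an element of $V^\times$. Conjugating $v$ by this element does not change $\Nrd(v)$. Hence $u(P)$ is the restriction of $u(P_0)$ to $F_1$, and
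\[ \tilde{u}(P) = [\Gamma:G]\; u(P_0) = u(P_0). \]
\qed

\begin{Corollary}
Let $G$ be a $2$-group of maximal class and order at least $8$. Then $\Q(G)$ is rational if and only if $G$ has a generic polynomial over $\Q$, and this holds if and only if $G$ is not a quaternion group of order at least $16$. The group $SL_2(\mathbb{F}_q)$ has no generic polynomial over $\Q$ when $q \equiv \pm 1 \pmod 8$.
\end{Corollary}

\pf For $k=\Q$ the field $L$ is totally real, and $L \neq \Q$ exactly when $N \geq 8$. For $q \equiv \pm 1 \pmod 8$, the Sylow $2$-subgroups of $SL_2(\mathbb{F}_q)$ are quaternion groups of order at least $16$. Now apply theorems \ref{dihedral} and \ref{quaternion}. \qed

\end{document}
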